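\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,centernot}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\negl}{R^{-\infty}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\lr}[4]{#3\xleftrightarrow[#1]{#2}#4}
\newcommand{\nlr}[4]{#3\mathrel{\mathop{\centernot\longleftrightarrow}\limits_{#1}^{#2}}#4}

\begin{document}

\title[GFF level-sets in a random environment]{Equality of critical parameters for Gaussian free field level-sets in a random environment}
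\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study level-set percolation for the Gaussian free field on $\Z^d$, $d\ge3$, with random, uniformly elliptic conductances. For independent conductances with an arbitrary common law, and more generally for symmetric finite-range factors of independent variables, we prove that fast decay of connections, the appearance of an infinite cluster and local uniqueness all have the same threshold. Constant conductances give back the theorem of Duminil-Copin, Goswami, Rodriguez and Severo. We also show that the equality can fail for stationary ergodic conductances. The proof rests on a dimension-free hypercontractive estimate for the way in which the field depends on its environment.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The excursion sets of the Gaussian free field (GFF) on $\Z^d$, $d\ge3$, form a percolation model whose correlations are not summable. Renormalization describes them well above one level $h_{**}$ and below another level $\bar h$. Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS} proved that both levels equal the percolation threshold $h_*$. Their theorem led to the exact rates of decay off criticality \cite{GRS}. Its subcritical half was extended to a wide class of strongly correlated stationary Gaussian fields by Muirhead \cite{Mui}, and smooth fields with fast decay of correlations were treated by Severo \cite{Sev}.

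A natural next step is to let the field live in a disordered medium. Chiarini and Nitzschner \cite{CN} showed that the GFF with uniformly elliptic random conductances has a non-trivial, deterministic critical level. They also obtained upper and lower bounds on disconnection probabilities, whose agreement depends on an equality of critical parameters. Recently Chiarini, Liu and Nitzschner \cite{CLN} proved that the transition is non-trivial on supercritical Bernoulli clusters. To our knowledge, the equality of the critical parameters has remained open, even for independent conductances with two positive values.

The difficulty is that the known arguments use Gaussianity or positive association together with lattice symmetry. Given the conductances, the field is Gaussian and positively associated, but has no symmetry, and contains large regions that are locally subcritical or supercritical. After averaging over the conductances it is symmetric, but it is not Gaussian and no FKG inequality is available. In this article we overcome this by comparing the two laws with constants that do not depend on the scale.

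\subsection{Main result}
Fix $d\ge3$ and $\lambda\in(0,1]$. An \emph{environment} is a family $a=(a_e)$ of numbers in $[\lambda,1]$ indexed by the edges of $\Z^d$. Let $g=g^a$ be the Green function of
\[
\cL f(x)=\sum_{y\sim x}a_{xy}\,(f(x)-f(y)).
\]
Under the quenched law $\P^a$, the field $\varphi$ is centered Gaussian with covariance $g$. The environment has law $\Q$, and $\P=\int\P^a\,d\Q$ is the annealed law. We assume:

\begin{itemize}
\item[(H)] $\Q$ is invariant under the automorphisms of $\Z^d$, and there are independent variables $(\tau_v)_{v\in\Z^d}$ and an integer $k_0$ such that each $a_{xy}$ is a measurable function of $(\tau_v)_{|v-x|\le k_0}$.
\end{itemize}

This holds for i.i.d.\ conductances with any law on $[\lambda,1]$. The choice $a\equiv1/(2d)$ gives the field of \cite{DGRS}.

We use the definitions of \cite{DGRS}. Write $\lr{\Lambda}{\omega}{A}{B}$ if a nearest-neighbor path in $\omega\cap\Lambda$ joins $A$ to $B$. Let $B_R=\{x:|x|\le R\}$, where $|\cdot|$ is the sup-norm, and let $\partial B_R$ be its inner boundary. Set
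\[
h_*=\inf\big\{h:\P[\lr{}{\varphi\ge h}{0}{\infty}]=0\big\},\qquad
h_{**}=\inf\big\{h:\inf_{R\ge1}\P[\lr{}{\varphi\ge h}{B_R}{\partial B_{2R}}]=0\big\}.
\]
The event $\mathrm{Exist}(R,t)$ occurs if some cluster of $\{\varphi\ge t\}\cap B_R$ has diameter at least $R/5$. The event $\mathrm{Unique}(R,t)$ occurs if all its clusters of diameter at least $R/10$ lie in one cluster of $\{\varphi\ge t\}\cap B_{2R}$. Finally, $\bar h$ is the supremum of those $h$ for which there are $c,\rho>0$ with
\begin{equation}\label{eq:strong}
\min\big\{\P[\mathrm{Exist}(R,t)],\,\P[\mathrm{Unique}(R,t)]\big\}\ge1-e^{-cR^\rho}\quad\text{for all }t\le h,\ R\ge1.
\end{equation}

\begin{theorem}\label{thm:main}
Under \textup{(H)}, $\bar h=h_*=h_{**}$ in every dimension $d\ge3$.
\end{theorem}

The theorem also describes almost every fixed environment. Let $\mathrm{Fail}(R,h)$ be the event $\{\lr{}{\varphi\ge h}{B_R}{\partial B_{2R}}\}$ if $h>h_*$, and the complement of $\mathrm{Exist}(R,h)\cap\mathrm{Unique}(R,h)$ if $h<h_*$.

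\begin{corollary}[Annealed and quenched decay off criticality]\label{cor:main}
Assume \textup{(H)} and let $h\ne h_*$. There are $c,C,\rho>0$ such that
\[
\P[\lr{}{\varphi\ge h}{x}{y},\ \nlr{}{\varphi\ge h}{x}{\infty}]\le Ce^{-c|x-y|^\rho},\qquad x,y\in\Z^d.
\]
Moreover, for $\Q$-almost every $a$, every $K$ and all large $R$, each translate of $\mathrm{Fail}(R,h)$ by a vector of $B_{R^K}$ has $\P^a$-probability at most $e^{-cR^\rho}$.
\end{corollary}

One cannot replace (H) by ergodicity.

\begin{prop}\label{prop:counter}
For all $d\ge3$ and $\lambda<1$, there is a stationary ergodic law on environments with values in $\{\lambda,1\}$ for which $\bar h<h_{**}$.
\end{prop}

Two questions are not settled here. The first is whether ellipticity can be dropped, so as to include the percolation clusters of \cite{CLN}; our Propositions~\ref{prop:env} and \ref{prop:threshold} use it in an essential way. The second is whether there is an infinite cluster at $h_*$.

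\subsection{Key strategy: hypercontractivity and sharp thresholds}
The proof uses neither the theorem of \cite{DGRS} nor its interpolation scheme. It has three main steps.

The first step says that the environment alone cannot decide an event of the field. For finite $U\subset\Z^d$, let $\P^a_U$ be the law of the GFF $\psi$ that vanishes outside $U$. Its density is proportional to $\exp(-\frac12\sum_ea_e(\nabla_e\psi)^2)$. We also write $\Q$ for the expectation over the environment.

\begin{prop}\label{prop:env}
There is $c>0$, independent of $U$, with the following property. Let $E\subset\R^U$ be a Borel set of positive measure, $q(a)=\P^a_U[E]$ and $p=\Q[q]$.
\begin{enumerate}
\item[(i)] $\Q[q^{1+u}]\le p^{1+cu}$ for all $u\in[0,1]$.
\item[(ii)] If $E\subset[-b,b]^U$ with $b\ge1$, then $\Q[q^{-c/b^2}]\le p^{-2}$.
\end{enumerate}
\end{prop}

Part (i) yields the second step, a sharp threshold under the annealed law. Write $S^{+s}=S+B_s$.

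\begin{prop}\label{prop:threshold}
There are $c,C>0$ such that for all finite sets $S_1,S_2\subset\Lambda$, all integers $s\ge C$ with $d(S_1,S_2)>2s$, all $t\in\R$ and all $\delta>0$,
\[
\P\big[\lr{\Lambda}{\varphi\ge t}{S_1}{S_2}\big]\;\P\big[\nlr{\Lambda^{+s}}{\varphi\ge t-\delta}{S_1^{+s}}{S_2^{+s}}\big]\le Ce^{-c\delta\sqrt{\log s}}.
\]
\end{prop}

The third step is a finite-size statement. In Section~\ref{sec:env} we approximate $\varphi$ by fields $\varphi^n$ with range of dependence $4n$. Given a large integer $R$, put
\begin{equation}\label{eq:scales}
\begin{gathered}
\ell=\lceil\log^4R\rceil,\qquad L=\lceil\log^5R\rceil,\qquad\chi=\varphi^\ell,\qquad\omega_t=\{\chi\ge t\},\\
\eps=(\log\log R)^{-2},\qquad\eta=\exp\big(-(\log R)^{2/5}\big).
\end{gathered}
\end{equation}
Let $\mathrm{One}(t,\sigma,r)$ be the event that any two paths of $\omega_t\cap B_r$ from $B_\sigma$ to $\partial B_r$ are connected in $\omega_{t-\eps}\cap B_r$.

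\begin{prop}\label{prop:finite}
There is $\gamma=\gamma(d)\in(0,1)$ such that for $h<h_{**}$ and all large $R$, with $r_1=\lfloor R/4\rfloor$ and $\sigma_1=\lfloor r_1^\gamma\rfloor$, the event
\[
\mathcal E(R,h)=\mathrm{One}(h,\sigma_1,r_1)\cap\bigcap_{e\sim0}\big\{\lr{B_{R\log^3R}}{\omega_h}{B_{\sigma_1}}{B_{\sigma_1}(Re)}\big\}
\]
has probability at least $1-\eta$.
\end{prop}

To prove this, we use Proposition~\ref{prop:env}(ii) to show that two clusters at distance $O(\ell)$ can be joined at a cost $\eta$, even in the least favorable part of the environment. Since $2/5<1/2$, Proposition~\ref{prop:threshold} recovers any such loss for a small decrease of the level. Alternating these two operations, we aim a cluster at smaller and smaller targets. Renormalization then gives Theorem~\ref{thm:main}.

Several ingredients come from earlier work. The combination of sharp thresholds with a zone of uniqueness is inspired by \cite{DKT,CMT} on Bernoulli percolation, and gluing by sprinkling goes back to \cite{GM}. We use decision trees as in \cite{DRT,Mui}. The decomposition of the field and the final removal of the sprinkling follow \cite{DGRS}. Further credit is given along the way.

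\subsection*{Organization of the paper}
Sections~\ref{sec:env} and \ref{sec:threshold} prove Propositions~\ref{prop:env} and \ref{prop:threshold}. Section~\ref{sec:links} explains how to join nearby clusters, and Section~\ref{sec:finite} proves Proposition~\ref{prop:finite}. The main results are deduced in Section~\ref{sec:end}.

\subsection*{Notation}
We set $B_n(x)=x+B_n$. Constants $c,C>0$ may depend on $d,\lambda,k_0$ and, from Section~\ref{sec:links} on, on the fixed level $h$. The symbol $\negl$ stands for a nonnegative quantity that is $O(R^{-K})$ for every $K$, uniformly in the sets and the variable levels under discussion.

\section{Decomposition of $\varphi$ and dependence on the environment}\label{sec:env}

\subsection{Decomposition of $\varphi$}
Let $\kappa=1/(4d)$. Then $P=I-\kappa\cL$ is a lazy, symmetric transition kernel and $g=\kappa\sum_{k\ge0}P^k$. Uniformly in the environment, $P^k(x,y)\le C(k+1)^{-d/2}$; see \cite{Del}. As $P^k(x,y)=0$ for $k<|x-y|$,
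\begin{equation}\label{eq:green}
g(x,x)\ge\kappa,\qquad g(x,y)\le C(1+|x-y|)^{-1/2}.
\end{equation}
Take independent standard Gaussian variables $Z_k(x)$ and $Z_k(e)$, indexed by $k\ge0$ and by vertices and edges, and independent of $\tau$. Given $a$, the field
\[
W_k(x)=\Big(1-2\kappa\sum_{e\ni x}a_e\Big)^{1/2}Z_k(x)+\sum_{e\ni x}(\kappa a_e)^{1/2}Z_k(e)
\]
has covariance $P$. Put $\xi^{2j}=\sqrt\kappa P^jZ_{2j}$ and $\xi^{2j+1}=\sqrt\kappa P^jW_{2j+1}$, so that $\xi^k$ has covariance $\kappa P^k$. We define $\varphi^n=\sum_{k\le n}\xi^k$ and realize $\varphi$ as $\varphi^\infty$. For every $a$ and $n\le m\le\infty$,
\begin{equation}\label{eq:tail}
\P^a[|\varphi^m_x-\varphi^n_x|>u]\le2e^{-cu^2\sqrt n}.
\end{equation}
In particular, with the notation \eqref{eq:scales},
\begin{equation}\label{eq:approx}
\P^a\big[\,|\varphi-\chi|\le\eps/3\text{ on }B_{2R^3}\big]\ge1-\negl.
\end{equation}

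Let $V_v$ consist of $\tau_v$ and the Gaussian variables attached to $v$ and to the edges $\{v,v+e_i\}$, $i\le d$. The $V_v$ are independent under $\P$, and for $n\ge k_0$ the value $\varphi^n_x$ is a function of $(V_v)_{|v-x|\le2n}$. The annealed law of $\varphi^n$ is invariant under automorphisms. Under $\P^a$, both $\varphi$ and $\varphi^n$ have nonnegative covariances, so increasing functions of either field are positively correlated \cite{Pitt}. We call this the FKG inequality, and use it only under $\P^a$.

\subsection{Proof of Proposition~\ref{prop:env}}
Let $X_v$ be the vector of the gradients $\nabla_e\psi$ along the edges that touch $B_{k_0}(v)$. Let $D_v(a)$ be the relative entropy of the law of $X_v$ under $\P^a_U[\,\cdot\,|E]$ with respect to its law under $\P^a_U$. Only finitely many $v$ play a role.

\smallskip\noindent\emph{Step 1.} We claim that
\begin{equation}\label{eq:BL}
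\sum_vD_v(a)\le C\log(1/q(a)).
\end{equation}
Let $\cL_U$ be the precision matrix of $\psi$, so that $z=\cL_U^{1/2}\psi$ is standard Gaussian. Let $H_v\subset\R^U$ be the span of the linear forms that make up $X_v$, and let $\Pi_v$ be the orthogonal projection onto $\cL_U^{-1/2}H_v$. Then $X_v$ and $\Pi_vz$ determine each other. Since $\cL_U\le4d\,I$,
\[
\|\Pi_vz\|^2=\sup_{w\in H_v}\frac{\langle w,\psi\rangle^2}{\langle w,\cL_U^{-1}w\rangle}\le4d\sup_{w\in H_v}\frac{\langle w,\psi\rangle^2}{\|w\|^2}\le C\|X_v\|^2.
\]
The last constant is uniform because, up to translation, there are finitely many possible families of forms. Also $\sum_v\|X_v\|^2\le C\langle\psi,\cL_U\psi\rangle=C\|z\|^2$. Hence $\sum_v\Pi_v\le CI$.

Now \eqref{eq:BL} is the entropic Brascamp--Lieb inequality \cite{CC,BCLM}, whose proof we recall. If $f$ is the density of the conditioned law of $z$ with respect to the standard Gaussian measure, and $f_t$ is its Ornstein--Uhlenbeck evolution, then
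\[
\log(1/q)=\int_0^\infty\E\big[\|\nabla f_t\|^2/f_t\big]\,dt.
\]
The evolution commutes with taking marginals. So, by Cauchy--Schwarz, $D_v$ is at most the same integral with $\Pi_v\nabla f_t$ in place of $\nabla f_t$. Summing over $v$ gives the claim.

\smallskip\noindent\emph{Step 2.} Let $a$ and $a'$ differ only through $\tau_v$. Write $q,q'$ and $D,D'$ for the corresponding values of $q$ and $D_v$, and suppose that $\Delta=\log(q/q')\ge0$. We claim that
\begin{equation}\label{eq:point}
\Delta\min(\Delta,1)\le C(D+e^{-2\Delta}D').
\end{equation}
The density $J=d\P^{a'}_U/d\P^a_U$ is a function of $X_v$. The eigenvalues of $\cL_U^{-1}\cL'_U$ lie in $[\lambda,1/\lambda]$ and at most $C$ of them differ from $1$. Therefore
\begin{equation}\label{eq:J}
|\log J|\le C(1+\|X_v\|^2).
\end{equation}
The conditional probability $y(X_v)$ of $E$ given $X_v$ is the same in both environments. Let $\mu,\mu'$ be the two laws of $X_v$. By \eqref{eq:J} and Jensen's inequality, $\mu\wedge\mu'$ has mass at least $c$. Pinsker's inequality then gives
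\[
c(q-q')\le\int|y-q|\,d\mu+\int|y-q'|\,d\mu'\le q\sqrt{2D}+q'\sqrt{2D'},
\]
so that $\min(\Delta,1)^2\le C(D+e^{-2\Delta}D')$. Furthermore $q'/q=\E^a_U[J|E]$, whence
\begin{equation}\label{eq:Delta}
\Delta\le C\big(1+\E^a_U[\|X_v\|^2\,|\,E]\big)\le C(1+D).
\end{equation}
The second bound is the entropy inequality, together with $\E^a_Ue^{c\|X_v\|^2}\le2$. These two estimates imply \eqref{eq:point}. In case (ii), the first bound in \eqref{eq:Delta} also gives $\Delta\le Cb^2$.

\smallskip\noindent\emph{Step 3.} We conclude by Herbst's argument; compare \cite[Chapter~6]{BLM} and \cite{MOS}. In case (i), let $\theta\in[1,2]$ and set $b=1$. In case (ii), let $\theta\in[-b^{-2},1]$. In both cases,
\[
(q^\theta-q'^\theta)\,\theta\Delta\le Cb^2\theta^2q^\theta\Delta\min(\Delta,1)\le Cb^2\theta^2(q^\theta D+q'^\theta D'),
\]
where we used \eqref{eq:point} and $q^\theta e^{-2\Delta}\le q'^\theta$. Let $q_v$ be the value of $q$ after resampling $\tau_v$. Subadditivity of entropy, Jensen's inequality and \eqref{eq:BL} give
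\[
\Ent_\Q(q^\theta)\le\frac12\sum_v\Q\big[(q^\theta-q_v^\theta)(\log q^\theta-\log q_v^\theta)\big]\le K\theta^2\,\Q[q^\theta\log(1/q)],
\]
with $K=Cb^2\ge b^2$. For $\Psi(\theta)=\log\Q[q^\theta]$, this reads $\theta\Psi'-\Psi\le-K\theta^2\Psi'$. Thus $(K+1/\theta)\Psi(\theta)$, which extends smoothly to $\theta=0$, is non-increasing on the interval considered. Recall that $\Psi(1)=\log p\le0$. Comparing $\theta=1$ with $\theta=1+u$ gives (i), and comparing $\theta=-1/(2K)$ with $\theta=1$ gives (ii).\qed

\smallskip
As $U\uparrow\Z^d$, the finite-dimensional marginals of $\P^a_U$ converge in total variation to those of $\P^a$. So (i) also holds for $q=\P^a[E]$ whenever $E$ depends on finitely many values of $\varphi$.

\section{The sharp threshold}\label{sec:threshold}

We prove Proposition~\ref{prop:threshold} by showing that the level at which a connection appears is concentrated. For Gaussian fields, this use of superconcentration \cite{Cha} appears in \cite{MRV}. The averaging over neighborhoods is in the spirit of \cite{BKS,DKT}.

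\subsection{Saddles}
For a box $\Lambda$ and a set $\omega$ of open sites, call two sites of $\partial\Lambda$ equivalent if they are equal or are connected in $\omega\cap\Lambda$. Let $N_\Lambda(\omega)$ be the number of classes. It is decreasing in $\omega$ and at most $|\partial\Lambda|$.

Call $x$ an \emph{$r$-saddle} if two of its neighbors lie in distinct clusters of $\{\varphi>\varphi_x\}\cap B_r(x)$, both of which meet $\partial B_r(x)$. Then
\begin{equation}\label{eq:saddle}
\P[x\text{ is an $r$-saddle}]\le C/r.
\end{equation}
Indeed, open the sites of $\Lambda=B_{\lfloor r/2\rfloor}$ in decreasing order of $\varphi$, whose values are almost surely distinct. Each $r$-saddle in $\Lambda\setminus\partial\Lambda$ lowers $N_\Lambda$ when it is opened. So there are at most $|\partial\Lambda|$ of them, and \eqref{eq:saddle} follows by translation invariance.

\subsection{Proof of Proposition~\ref{prop:threshold}}
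We may assume that some path in $\Lambda$ joins $S_1$ to $S_2$. For $0\le m\le s$, let $H_m$ be the largest $t$ such that $S_1^{+m}$ and $S_2^{+m}$ are connected in $\{\varphi\ge t\}\cap\Lambda^{+m}$. Let $x_m$ be the site of $\Lambda^{+m}$ where $\varphi$ takes the value $H_m$. Put $H=\frac1s\sum_{m=1}^sH_m$. Since $H_0\le H\le H_s$, it suffices to bound $\P[H\ge t]\,\P[H<t-\delta]$.

Let $w=(\log s)^{-1/2}$, $b=\lfloor s^{1/(2d+2)}\rfloor$ and $r=b^{d+1}$. For $t\in\R$, set $I=\{t\le H<t+w\}$ and $Y=\min(\max(H,t),t+w)$. We first show that
\begin{equation}\label{eq:var}
\Q[\Var^a(Y)]\le Cw^2\,\P[I].
\end{equation}
Given $a$, let $\varphi'$ be an independent copy of $\varphi$ and $\varphi^{(u)}=u\varphi+\sqrt{1-u^2}\,\varphi'$. For vector-valued $f$, define
\[
\mathcal Q(f)=\int_0^1\E^a\big\langle f(\varphi),g\,f(\varphi^{(u)})\big\rangle\,du.
\]
This quadratic form is nonnegative and bounded by $\E^a\langle f,gf\rangle$. The Gaussian covariance formula \cite{Cha} states that $\Var^a(Y)=\mathcal Q(\nabla Y)$. Here $\nabla Y=1_I\frac1s\sum_m\delta_{x_m}$ almost everywhere.

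Call $m$ \emph{exceptional} for $x$ if $|d(x,S)-m|\le r$ for some $S\in\{S_1,S_2,\Lambda\}$. Suppose that $m$ is not exceptional for $x_m$, and take an optimal self-avoiding path. If $d(x_m,S_1)<m-r$, then the part of the path after $x_m$ would be admissible and have a larger minimum. The same applies to $S_2$. Hence $B_r(x_m)$ is disjoint from $S_1^{+m}\cup S_2^{+m}$, and it is contained in $\Lambda^{+m}$. By optimality, $x_m$ is an $r$-saddle.

Write $\nabla Y=f_0+\frac1s\sum_{m=1}^sf_m$, where $f_m=1_I\delta_{x_m}$ if $m$ is not exceptional for $x_m$, and $f_m=0$ otherwise. By convexity,
\[
\Var^a(Y)\le2\mathcal Q(f_0)+\frac2s\sum_{m=1}^s\mathcal Q(f_m).
\]
The entries of $f_0$ lie in $[0,Cr/s]$ and have sum at most $1_I$. So \eqref{eq:green} gives
\[
\mathcal Q(f_0)\le C(b^dr/s+b^{-1/2})\,\P^a[I]\le Cb^{-1/2}\,\P^a[I].
\]
For $m\ge1$ and $z\in b\Z^d$, let $E_z$ be the event that $f_m\neq0$ and $x_m\in B_{2b}(z)$. Then $\sum_z\P[E_z]\le C\P[I]$, and $\P[E_z]\le C/b$ by \eqref{eq:saddle}. Gaussian hypercontractivity bounds $\P^a[\varphi\in E_z,\,\varphi^{(u)}\in E_z]$ by $\P^a[E_z]^{2/(1+u)}$. Separating the pairs of sites at distance more than $b$ from the others, we get
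\[
\mathcal Q(f_m)\le Cb^{-1/2}\,\P^a[I]+C\sum_z\int_0^1\P^a[E_z]^{2/(1+u)}\,du.
\]
By Proposition~\ref{prop:env}(i), the $\Q$-expectation of the last sum is at most
\[
\sum_z\P[E_z]\int_0^1(C/b)^{c(1-u)}\,du\le\frac{C\,\P[I]}{\log b}.
\]
This proves \eqref{eq:var}.

Now let $q=\P^a[H<t]$ and $p(t)=\P[H<t]$. We have $\Var^a(Y)\ge w^2q(1-q-\P^a[I])$. By \eqref{eq:var} and Proposition~\ref{prop:env}(i) with $u=1$,
\[
C\big(p(t+w)-p(t)\big)\ge\Q[q(1-q)]\ge p(t)-p(t)^{1+c}\ge c\,p(t)(1-p(t)).
\]
So the ratio $p/(1-p)$ grows by a factor at least $1+c$ when $t$ increases by $w$. It follows that $p(t-\delta)(1-p(t))\le(1+c)^{-\lfloor\delta/w\rfloor}$.\qed

\smallskip
We use the proposition in the following form, which follows from \eqref{eq:approx} and $\eps\sqrt{\log R}\gg\log(1/\eta)$. Fix $K\ge1$ and let $R$ be large. If $s\ge R^{1/K}$, $d(S_1,S_2)>2s$ and $\Lambda^{+s}\subset B_{R^3}$, then
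\begin{equation}\label{eq:boost}
\P[\lr{\Lambda}{\omega_t}{S_1}{S_2}]\ge\eta^K\quad\Longrightarrow\quad\P[\lr{\Lambda^{+s}}{\omega_{t-\eps}}{S_1^{+s}}{S_2^{+s}}]\ge1-\eta^4.
\end{equation}

\section{Links and the insertion lemma}\label{sec:links}

This section plays the role of the bridging lemma of \cite{DGRS}. Our only information about a level $h<h_{**}$ comes from the definition of $h_{**}$ and a union bound:
\begin{equation}\label{eq:apriori}
\P[\lr{}{\varphi\ge h}{0}{\partial B_n}]\ge cn^{-d},\qquad n\ge1.
\end{equation}

\subsection{The cost of a link}

\begin{lemma}\label{lem:cost}
Let $h<h_{**}$, $n\ge2$ and $|x-y|\le n$. There is a function $T\ge0$ of $(\tau_v)_{v\in B_{Cn}(x)}$ such that
\[
\P^a[\lr{B_{Cn}(x)}{\varphi\ge h}{x}{y}]\ge e^{-T}\qquad\text{and}\qquad\Q\big[\exp(cT/\log^3n)\big]\le2.
\]
\end{lemma}

\begin{proof}
Fix $\delta>0$ with $h+2\delta<h_{**}$, and let $m$ be large. By \eqref{eq:apriori} and symmetry, some $z\in\partial B_m$ with $z_1=m$ is connected to $0$ in $\{\varphi\ge h+2\delta\}\cap B_m$ with probability at least $cm^{-2d}$.

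By the Markov property, $\varphi=\psi+\zeta$ under $\P^a$, where $\psi$ has law $\P^a_{B_{2m}}$ and $\zeta$ is an independent centered Gaussian field. On $B_m$ the variance of $\zeta$ is at most $Cm^{-1/2}$, by \eqref{eq:green}. Hence the event
\[
E=\{\lr{B_m}{\psi\ge h+\delta}{0}{z}\}\cap\{\max|\psi|\le\log m\}
\]
has annealed probability at least $m^{-3d}$, and $\P^a[\lr{B_m}{\varphi\ge h}{0}{z}]\ge\frac12\P^a[E]$. The variable $T=\log(2/\P^a[E])$ depends only on the conductances touching $B_{2m}$. Proposition~\ref{prop:env}(ii) gives $\Q[\exp(cT/\log^2m)]\le2m^{6d}$. By Jensen's inequality, the lemma holds for the pair $0,z$.

By reflection, as in \cite{Cerf}, it also holds for the pair $z,2me_1$. Any vector $y-x$ is a sum of at most $d$ vectors $\pm2me_i$, with $m\le n$ large, and of at most $C$ unit vectors. Each site is open with $\P^a$-probability at least $c$. The FKG inequality lets us add the costs, and H\"older's inequality bounds the exponential moment of their sum.
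\end{proof}

A \emph{link} is a pair $(x,y)$ with $x\in B_{R^3}$ and $|x-y|\le5\ell$; we call $x$ its \emph{base}. It is \emph{realized} in $\omega$ if $x$ and $y$ are connected in $\omega\cap B_L(x)$. To \emph{add} it to $\omega$ is to declare $x$ and $y$ open and adjacent.

Lemma~\ref{lem:cost} alone does not control the worst link well enough. The next lemma gains from the number of routes available when $d\ge3$.

\begin{lemma}\label{lem:links}
Let $h<h_{**}$. With $\Q$-probability $1-\negl$, every link is realized in $\{\varphi\ge h\}$ with $\P^a$-probability at least $\eta^{1/3}$.
\end{lemma}

\begin{proof}
Fix a link $(x,y)$. Let $M=\lceil(\log R)^{3/8}\rceil$ and $t_k=(1+1/M)^k$. Let $K\le CM\log\ell$ be the first index with $t_K\ge5\ell$. For each of the $M^2$ vectors $w=(M,i,j,0,\dots,0)$, $0\le i,j<M$, put $w_k=\lfloor t_kw\rfloor$ and consider the route
\[
x,\quad x+w_0,\quad\dots,\quad x+w_K,\quad y+w_K,\quad\dots,\quad y+w_0,\quad y.
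\]
We realize the first and last steps by opening a fixed path, which has $\P^a$-probability at least $e^{-CM}$. Every other step has length at most $2t_k$ and an endpoint $x+w_k$ or $y+w_k$. We give it the cost $T$ from Lemma~\ref{lem:cost} with $n=\lceil2t_k\rceil$. For large $R$, all these connections lie in $B_L(x)$.

Each $\tau_v$ enters at most $C$ costs, counting all routes. Indeed, suppose that $|v-x-t_kw|\le Ct_k$. The first coordinate gives $t_k(M-C)\le v_1-x_1\le t_k(M+C)$. This leaves a bounded number of choices for $k$, and then for $w$. The same holds with $y$ in place of $x$.

Finner's inequality \cite{Fin} states that $\E\prod_iY_i\le\prod_i\|Y_i\|_k$ for nonnegative functions of independent variables, if each variable enters at most $k$ of the functions. There are at most $CM^3\log\ell$ costs, so their sum $\Sigma$ satisfies
\[
\Q\big[\exp(c\Sigma/\log^3\ell)\big]\le2^{CM^3\log\ell}.
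\]
Thus $\Sigma\le CM^3\log^4\ell$ with probability at least $1-e^{-M^3}$. In that case some route has total cost at most $CM\log^4\ell\le\frac13\log(1/\eta)$, and the FKG inequality gives the required bound for $(x,y)$. Since $M^3\ge(\log R)^{9/8}$, a union bound over the links completes the proof.
\end{proof}

\subsection{The insertion lemma}
Below, functions of a configuration depend on finitely many sites.

\begin{lemma}[Insertion]\label{lem:insert}
Let $h<h_{**}$ and let $R$ be large. Let $F$ and $(G_i)_{i\in\mathcal I}$ be increasing functions, with $|\mathcal I|\le R^{10d}$ and $0\le G_i-F\le R^{10d}$. Suppose that each $i$ comes with one or two links, and that $G_i=F$ whenever these are realized. Suppose also that each site is the base of such a link for at most $m$ indices $i$. Then for all $t\le h$,
\[
\sum_{i\in\mathcal I}\E[(G_i-F)(\omega_t)]\le-\frac m\eta\,\frac d{dt}\E[F(\omega_t)]+\negl.
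\]
\end{lemma}

\begin{proof}
Fix $\delta>0$ with $h+2\delta<h_{**}$. Let $a$ satisfy the conclusion of Lemma~\ref{lem:links} at level $h+2\delta$; the other environments contribute $\negl$. Fix $i$, and let $\Lambda_i$ be the union of the boxes $B_L(x)$ around the bases of its links. Let $H$ be the largest $u$ for which these links are realized in $\omega_u$, and put
\[
W=\min\big(1,(H-t)_+/\delta\big).
\]
By \eqref{eq:approx} and the FKG inequality, $\E^aW\ge\eta^{2/3}/4$.

Evaluate $F$ and $G_i$ at $\omega_t$. Then $FW=G_iW$, and the FKG inequality gives $\E^a[FW]\ge\E^a[G_i]\,\E^a[W]$. Also, $\delta^{-1}\sum_{z\in\Lambda_i}\chi_z-W$ is an increasing function of $\chi$. Using the FKG inequality again, as in \cite{New}, we find
\[
\E^a[W]\,\E^a[G_i-F]\le\Cov^a(F,W)\le\frac1\delta\sum_{z\in\Lambda_i}\Cov^a(F,\chi_z).
\]
The last covariances are nonnegative, and each $z$ lies in at most $m|B_L|$ of the sets $\Lambda_i$. The rows of the covariance matrix of $\chi$ sum to $\kappa(\ell+1)$, so Gaussian integration by parts gives
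\[
\sum_z\Cov^a(F,\chi_z)=-\kappa(\ell+1)\frac d{dt}\E^a[F(\omega_t)].
\]
Sum over $i$, use $C\ell|B_L|\le\eta^{-1/3}$, and integrate over $a$. The derivative commutes with this integral, because the component $\xi^0$ makes $\E^a[F(\omega_t)]$ smooth in $t$, uniformly in $a$.
\end{proof}

\section{The finite-size statement}\label{sec:finite}

Throughout this section, $h<h_{**}$ is fixed and $R$ is large.

\subsection{Arms and gluing}

\begin{lemma}\label{lem:arm}
$\P[\lr{}{\omega_h}{0}{\partial B_R}]\ge\eta^3$.
\end{lemma}

\begin{proof}
Suppose not, and fix $h'\in(h,h_{**})$. Let $N=R^2$. Let $F$ be the indicator that $0$ is connected to $\partial B_N$ in $B_{2N}$, and $f(t)=\E[F(\omega_t)]$ for $t\in[h,h']$. Note that $1-f(t)\ge\P[\chi_0<h]\ge c$.

We apply the OSSS inequality \cite{OSSS}, for general product spaces as in \cite{DRT}, to the variables $V_v$. It states that $f(1-f)\le\sum_v\delta_v\mathrm{Inf}_v$. Here $\delta_v$ is the probability that a given algorithm determining $F$ reads $V_v$, and $\mathrm{Inf}_v$ is the probability that resampling $V_v$ changes $F$. Choose $k$ uniformly in $\{1,\dots,N\}$ and explore the clusters of $\partial B_k$ in $B_N$. A site is examined only if it lies on $\partial B_k$ or has a neighbor connected to $\partial B_k$. Hence
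\[
\delta_v\le C\ell^d(R/N+\eta^3)\le C\ell^d\eta^3.
\]

By exchangeability, $\mathrm{Inf}_v$ is twice the probability that resampling changes $F$ from $0$ to $1$. When it does, let $x$ and $y$ be the first and last visits to $B_{2\ell}(v)$ of a new open path from $0$ to $\partial B_N$ in $B_N$. Adding the link $(x,y)$ to the original configuration then changes $F$ to $1$. Let $G_{xy}$ be the value of $F$ with this link added. Lemma~\ref{lem:insert} gives
\[
\sum_v\mathrm{Inf}_v\le C\ell^d\sum_{(x,y):\,x,y\in B_N}\E[G_{xy}-F]\le-C\ell^{2d}\eta^{-1}f'+\negl.
\]
Altogether $f\le-\eta f'+\negl$ on $[h,h']$. So $f(h')\le e^{-(h'-h)/\eta}+\negl$, which is smaller than any power of $R$. This contradicts \eqref{eq:apriori} and \eqref{eq:approx}.
\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
For $t\le h$ and $\{0\},A,T\subset\Lambda\subset B_{R^2}$,
\[
\P[\lr{\Lambda^{+L}}{\omega_{t-\eps}}{0}{T}]\ge\eta^2\,\P[\lr{\Lambda}{\omega_t}{0}{A}]\,\min_{z\in A}\P[\lr{\Lambda}{\omega_t}{z}{T}]-\negl.
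\]
\end{lemma}

\begin{proof}
Let $p$ be the product of the two probabilities on the right. Condition on the cluster of $0$ in $\omega_t\cap\Lambda$ being a given set $K$ that contains some $z\in A$. This event is independent of the values of $\chi$ outside $K'=K^{+(4\ell+1)}$.

If $T$ does not meet $K'$, consider the event that an open path in $\Lambda\setminus K'$ joins $T$ to a neighbor of $K'$. It contains $\{\lr{\Lambda}{\omega_t}{z}{T}\}$ and is independent of the conditioning. If it occurs, or if $T$ meets $K'$, then adding one link with endpoints in $\Lambda$ connects $0$ to $T$. Thus such a link exists with probability at least $p$, at level $t$ and hence at all lower levels.

Let $F$ be the indicator that $0$ is connected to $T$ in $\Lambda^{+L}$, and $f(u)=\E[F(\omega_u)]$. Apply Lemma~\ref{lem:insert} to the functions obtained from $F$ by adding one of these links. It gives $p-f(u)\le-C\ell^d\eta^{-1}f'(u)+\negl$ for $u\le t$. Integrating over $[t-\eps,t]$, we get $\eps p\le C\ell^d\eta^{-1}f(t-\eps)+\negl$.
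\end{proof}

\begin{lemma}\label{lem:aim}
There is $C_1=C_1(d)\ge2$ such that for all integers $1\le u\le n\le R$ and all $y\in B_n$,
\[
\P\big[\lr{B_{C_1(n+L)}}{\omega_h}{0}{B_{C_1u}(y)}\big]\ge(\eta u/n)^{C_1}.
\]
\end{lemma}

\begin{proof}
Fix $h'\in(h,h_{**})$. For $1\le m\le n$, Lemma~\ref{lem:arm}, a union bound and symmetry provide $z\in\partial B_m$ with $z_1=m$ and
\[
\P[\lr{B_n}{\omega_{h'}}{0}{B_u(z)}]\ge c\eta^3(u/n)^d.
\]
The same bound holds for $(m,-z_2,\dots,-z_d)$, whose sum with $z$ is $2me_1$. So there are $z^1,\dots,z^k\in B_n$, with $k\le2d$, that satisfy this bound and whose sum is within distance $1$ of $y$. Put $A_j=B_{ju}(z^1+\dots+z^j)$. Apply Lemma~\ref{lem:glue} for $j=0,\dots,k-1$, with $A=A_j$, $T=A_{j+1}$ and $\Lambda=B_{(4d+1)n+jL}$. Each application multiplies our lower bound by at least $\eta^6(u/n)^d$. The level drops by at most $2d\eps<h'-h$ in total.
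\end{proof}

\subsection{A zone of uniqueness}
The next lemma is a sprinkled analogue of the two-arm estimates in \cite{AKN,Cerf}. Set $\gamma=1/(4C_2)$, where $C_2=2C_1+2d+1$.

\begin{lemma}\label{lem:one}
For $t\le h$ and integers $R^{\gamma/3}\le r\le R$, we have $\P[\mathrm{One}(t,\lfloor r^\gamma\rfloor,r)]\ge1-r^{-1/2}$.
\end{lemma}

\begin{proof}
Put $\sigma=\lfloor r^\gamma\rfloor$ and $\Lambda=B_{\lfloor r/2\rfloor}$, and let $p$ be the probability that the event fails. Fix $u\in[t-\eps,t]$. For $x\in B_{r/4}$, let $E_x$ be the event that two distinct clusters of $\omega_u\cap\Lambda$ meet both $B_\sigma(x)$ and $\partial\Lambda$. It occurs whenever the translate of $\mathrm{One}(t,\sigma,r)$ by $x$ fails. So $\P[E_x]\ge p$.

Condition on the union of the clusters of $\omega_u\cap\Lambda$ that meet $\partial\Lambda$ being a set $K$ for which $E_x$ holds. Let $K_1$ be one of its clusters that meets $B_\sigma(x)$, and let $K_2=K\setminus K_1$. Choose $x_i\in K_i\cap B_\sigma(x)$. Put $K_i'=K_i^{+(4\ell+1)}$ and $B=B_{4C_1\sigma}(x)$. The conditioning does not affect the law of $\chi$ on $B\setminus(K_1'\cup K_2')$.

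By Lemma~\ref{lem:aim}, the unconditioned probability that an open path in $B$ joins $x_1$ to $B_{C_1}(x_2)\subset K_2'$ is at least $\sigma^{-2C_1}$. If no site of $B$ is within distance $4\ell+2$ of both $K_1$ and $K_2$, such a path contains a piece in $B\setminus(K_1'\cup K_2')$ from a neighbor of $K_1'$ to a neighbor of $K_2'$. In either case, with conditional probability at least $\sigma^{-2C_1}$, two links based in $B$ can be added so as to join $K_1$ to $K_2$. This lowers the function $N_\Lambda$ of Section~\ref{sec:threshold}.

Apply Lemma~\ref{lem:insert} to $F=-N_\Lambda$ and to the functions obtained by adding such a pair of links, for some $x\in B_{r/4}$. Each pair serves at most $C\sigma^d$ sites $x$, and we may take $m=C\sigma^d\ell^{2d}$. Therefore
\[
p\,r^d\le\sigma^{C_2}\frac d{du}\E[N_\Lambda(\omega_u)]+\negl.
\]
Integrating over $u$ gives $\eps p\,r^d\le Cr^{1/4}r^{d-1}$, which is enough.
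\end{proof}

\subsection{Proof of Proposition~\ref{prop:finite}}
Fix $h'\in(h,h_{**})$, and put $r=\lfloor\sqrt{\sigma_1}\rfloor$ and $s=\lfloor r^\gamma\rfloor$. We first show how to repair a loss of probability. For fixed $K$, and for $t\le h'$, $y\in B_R$, $0\le u\le R$ and $2R\le n\le R^2$,
\begin{equation}\label{eq:repair}
\P[\lr{B_n}{\omega_t}{0}{B_u(y)}]\ge\eta^K\quad\Longrightarrow\quad\P[\lr{B_{n+s}}{\omega_{t-2\eps}}{0}{B_{u+2r}(y)}]\ge\eta^4.
\end{equation}
If $|y|\le u+2r$, the event on the right only asks that $0$ be open. Otherwise, \eqref{eq:boost} shows that with probability at least $1-\eta^4$, a path of $\omega_{t-\eps}\cap B_{n+s}$ joins $B_s$ to $B_{u+s}(y)$. This path crosses $\partial B_r$. If also $0$ is connected to $\partial B_r$ in $\omega_{t-\eps}$, and $\mathrm{One}(t-\eps,s,r)$ holds, then the event on the right occurs. By Lemmas~\ref{lem:arm} and \ref{lem:one}, its probability is at least $\eta^3-\eta^4-r^{-1/2}\ge\eta^4$.

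Let $J=\lceil\log_2\log_2R\rceil$. For $0\le j\le J$, put
\[
u_j(y)=2^{-2^j}|y|+4^{j+1}r,\qquad n_j=4^{j+1}C_1R,\qquad t_j=h'-(3j+2)\eps.
\]
Note that $u_j(y)\le R$ on $B_R$ and $n_j\le CR\log^2R$. We claim that
\begin{equation}\label{eq:induction}
\P[\lr{B_{n_j}}{\omega_{t_j}}{0}{B_{u_j(y)}(y)}]\ge\eta^4\qquad\text{for all }y\in B_R.
\end{equation}
Let $j=0$. If $|y|<2C_1$, the target contains $0$. Otherwise apply Lemma~\ref{lem:aim} at level $h'$, with $n=|y|$ and $u=\lfloor|y|/(2C_1)\rfloor$, and then apply \eqref{eq:repair}.

Assume \eqref{eq:induction} for some $j<J$. Let $A=B_{u_j(y)}(y)$, and let $T$ be the ball of radius $2^{-2^{j+1}}|y|+2\cdot4^{j+1}r$ around $y$. For $z\in A$, we apply \eqref{eq:induction} to $y-z$ and translate by $z$. This shows that $z$ is connected to $T$ in $\omega_{t_j}\cap B_{2n_j}$ with probability at least $\eta^4$. By Lemma~\ref{lem:glue}, $0$ is connected to $T$ in $\omega_{t_j-\eps}\cap B_{2n_j+L}$ with probability at least $\eta^{11}$. Now \eqref{eq:repair} with $K=11$ gives \eqref{eq:induction} for $j+1$.

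Finally, let $e\sim0$. We have $u_J(Re)+s\le\sigma_1$ and $n_J+s\le R\log^3R$. Also $t_J-\eps\ge h$, because $J\eps\to0$. By \eqref{eq:induction} and \eqref{eq:boost}, each of the $2d$ connections in $\mathcal E(R,h)$ has probability at least $1-\eta^4$. Together with Lemma~\ref{lem:one}, this gives $\P[\mathcal E(R,h)]\ge1-2d\eta^4-r_1^{-1/2}\ge1-\eta$.\qed

\section{Proofs of the main results}\label{sec:end}

The inequality $h_*\le h_{**}$ is immediate. If $\mathrm{Exist}(2^jR,h)$ and $\mathrm{Unique}(2^jR,h)$ hold for all $j\ge0$, there is an infinite cluster. So $\bar h\le h_*$. It remains to prove \eqref{eq:strong} for every $h<h_{**}$. Fix such an $h$, and $\delta\in(0,1)$ with $h+3\delta<h_{**}$.

\subsection{Renormalization}\label{sec:renorm}
We use a sprinkled recursion of the type found in \cite{RS}. Let $R$ be large, so that in particular $\eps\le\delta$. Put $L_k=100^k\lceil R\log^3R\rceil$. The \emph{cell} of $x\in R\Z^d$ is the set of sites in $x+[-R/2,R/2)^d$. Call $x$ \emph{good} if
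\begin{enumerate}
\item[(a)] the translate of $\mathcal E(R,h+3\delta)$ by $x$ occurs;
\item[(b)] $|\chi-\xi^0|\le R$ on the cell of $x$;
\item[(c)] $|\varphi-\chi|\le\delta$ on $B_{L_0}(x)$.
\end{enumerate}
Call $x$ \emph{$k$-good} if (a) and (b) hold and $|\varphi^{L_k}-\chi|\le(1-2^{-k-1})\delta$ on $B_{L_0}(x)$. Other sites are \emph{bad}, respectively \emph{$k$-bad}. Sites of $R\Z^d$ are $*$-adjacent if their distance is $R$.

Let $p_k$ be the supremum over $x$ of the probability that a $*$-path of $k$-bad sites goes from $B_{L_k}(x)$ to the complement of $B_{2L_k}(x)$. This event depends on the $V_v$ with $v\in B_{6L_k}(x)$. Consider such a path at scale $k+1$, stopped at its first exit. If $|\varphi^{L_{k+1}}-\varphi^{L_k}|\le2^{-k-2}\delta$ on $B_{3L_{k+1}}(x)$, all its sites are $k$-bad. Its two ends then give two independent events at scale $k$, centered at points of $L_k\Z^d$. By \eqref{eq:tail},
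\begin{equation}\label{eq:rec}
p_{k+1}\le C_3p_k^2+CL_k^d\exp\big(-c\delta^24^{-k}\sqrt{L_k}\big),
\end{equation}
with $C_3=C_3(d)$. Proposition~\ref{prop:finite} gives $p_0\le C(\log R)^{3d}\eta+\negl$. Fix $R$ so large that $p_0\le e^{-1}/(2C_3)$, and that the last term of \eqref{eq:rec} is at most $e^{-2^{k+1}}/(4C_3)$ for every $k$. Then $p_k\le e^{-2^k}/(2C_3)$ by induction. From now on, constants may depend on $R$.

For large $N$, choose $k$ with $L_k\le\sqrt N<L_{k+1}$. If $|\varphi-\varphi^{L_k}|\le2^{-k-1}\delta$ on $B_{4N}$, then all bad sites of $B_{3N}$ are $k$-bad. By \eqref{eq:tail} and a union bound, there is $\rho\in(0,1/3)$ such that, with probability at least $1-e^{-cN^\rho}$,
\begin{equation}\label{eq:small}
\text{every bad $*$-cluster meeting $B_{2N}$ has diameter at most $4\sqrt N$.}
\end{equation}

\begin{lemma}\label{lem:ubiq}
If $N$ is large and \eqref{eq:small} holds, there is a cluster $\mathcal C$ of $\{\varphi\ge h+\delta\}\cap B_{2N}$ with the following property. Every path in $B_N$ of diameter at least $5\sqrt N$ visits a cell that meets $\mathcal C$ and on which $|\varphi-\xi^0|\le R+1$.
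\end{lemma}

\begin{proof}
We work in the lattice $R\Z^d$. Let $\mathbb B=R\Z^d\cap B_{N+R}$. For a bad $*$-cluster $K$ meeting $\mathbb B$, let $\hat K$ be the complement of the infinite nearest-neighbor component of $K^c$. It has the same diameter as $K$. The sites outside $\hat K$ that are $*$-adjacent to $K$ are good, and they form a nearest-neighbor connected set \cite{Tim}. Let $\mathcal G$ be the set of sites of $\mathbb B$ that lie in no $\hat K$.

Join two sites of $\mathcal G$ by a path in $\mathbb B$. Replace the part from its first to its last visit to the first bad cluster it meets by a detour around that cluster, and repeat. This shows that $\mathcal G$ lies in one connected set of good sites within $B_{N+5\sqrt N}$. By (a) and (c), the paths provided by (a) at these sites belong to a single cluster $\mathcal C$ of $\{\varphi\ge h+\delta\}\cap B_{2N}$. It meets the cell of every site of $\mathcal G$, and $|\varphi-\xi^0|\le R+1$ on these cells.

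It remains to see that a path in $\mathbb B$ of diameter more than $4\sqrt N$ visits $\mathcal G$. If it starts outside $\mathcal G$, choose a maximal $\hat K$ containing its first site. Its first site $x$ outside $\hat K$ is adjacent to $K$, and is therefore good. If $x$ belonged to some $\hat K'$, the finite component of the complement of $K'$ containing $x$ would contain $K$. Then $\hat K'$ would strictly contain $\hat K$. So $x\in\mathcal G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We argue as in \cite[Section~4.3]{DGRS}. Condition on the field $\varphi-\xi^0$ and on the set $\{\varphi\ge h+\delta\}$. They determine whether a cluster $\mathcal C$ as in Lemma~\ref{lem:ubiq} exists. Suppose that it does, fix one, and call the cells described in the lemma \emph{useful}. Let $t\le h$. As $\mathcal C$ comes within $C\sqrt N$ of both $0$ and $\partial B_N$, the event $\mathrm{Exist}(N,t)$ holds.

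The field $\xi^0$ is i.i.d.\ Gaussian and independent of $\varphi-\xi^0$. So the events $\{\varphi_x\ge t\}$ are conditionally independent. In a useful cell, each has conditional probability at least
\[
c_0=\inf_{|u|\le R+1}\P[\xi^0_0+u\ge h\mid\xi^0_0+u<h+\delta]>0.
\]
Explore the cluster of a site $x$ in $\{\varphi\ge t\}\cap B_N$ one cell at a time. Start with the cell containing $x$. At each step, reveal a new cell that contains a site of $B_N$ adjacent to the part of the cluster found so far.

A newly revealed useful cell is entirely open with conditional probability at least $c_0^{R^d}$, and then $x$ is connected to $\mathcal C$ in $B_{2N}$. A cluster of diameter at least $N/10$ meets at least $N^{1/3}$ useful cells, and all of them are revealed. Hence $\mathrm{Unique}(N,t)$ fails with conditional probability at most $|B_N|(1-c_0^{R^d})^{N^{1/3}}$.

This proves \eqref{eq:strong} at all large scales $N$, uniformly in $t\le h$. For bounded $N$ we decrease $c$, since both events hold when $\varphi\ge h$ on $B_{2N}$.\qed

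\subsection{Proof of Corollary~\ref{cor:main}}
We first check that
\begin{equation}\label{eq:fail}
\P[\mathrm{Fail}(N,h)]\le Ce^{-cN^\rho},\qquad N\ge1.
\end{equation}
For $h<h_*=\bar h$, this is \eqref{eq:strong}. For $h>h_*=h_{**}$, choose $\delta>0$ with $h-\delta>h_{**}$. Repeat the recursion of Section~\ref{sec:renorm} with nearest-neighbor paths in $\Z^d$ and $L_k=100^kL_0$. Now call $x$ bad if $\varphi_x\ge h$, and $k$-bad if $\varphi^{L_k}_x\ge h-2^{-k-1}\delta$. Then \eqref{eq:rec} holds as before. By the definition of $h_{**}$ and \eqref{eq:tail}, $p_0$ tends to $0$ along some sequence $L_0\to\infty$. So \eqref{eq:small} holds for the clusters of $\{\varphi\ge h\}$ with probability at least $1-e^{-cN^\rho}$, which gives \eqref{eq:fail}.

Suppose that $0$ and $y$ lie in the same finite cluster, with $|y|\ge2$. If $h>h_*$, then $\mathrm{Fail}(\lfloor|y|/2\rfloor,h)$ occurs. If $h<h_*$, then $\mathrm{Fail}(2^j|y|,h)$ occurs for some $j\ge0$. This gives the annealed bound. By Markov's inequality, a given translate of $\mathrm{Fail}(N,h)$ has quenched probability above $e^{-cN^\rho/2}$ with $\Q$-probability at most $Ce^{-cN^\rho/2}$. A union bound and the Borel--Cantelli lemma give the quenched statement.\qed

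\subsection{Proof of Proposition~\ref{prop:counter}}
Let $(b_k)_{k\in\Z}$ be the stationary sequence made of alternating runs of $\lambda$'s and $1$'s, whose lengths are independent and are at least $n$ with probability $n^{-2}$. Set $a_{\{x,x+e_i\}}=b_{x_1}$ for all $x$ and $i$. This environment is stationary and ergodic. Let $h_1$ be the critical level for $a\equiv1$; it is finite \cite{RS} and positive \cite{DPR}. By scaling, the critical level for $a\equiv\lambda$ is $h_1/\sqrt\lambda$. Fix $h$ strictly between the two.

With probability tending to $1$ as $R\to\infty$, the interval $[-R/2,R/2]$ contains a run of $\lambda$'s, a later run of $1$'s and a still later run of $\lambda$'s, each longer than $R^{1/3}$. Fix such an environment, and consider the middle thirds of the three corresponding slabs. On each of them, $\chi$ has the same law as in a constant environment. By \eqref{eq:approx}, we may apply \eqref{eq:fail} for that constant environment, at levels close to $h$, to all boxes of radius of order $R^{1/4}$ in these regions and in $B_{3R}$.

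It follows that, with probability tending to $1$, the set $\{\varphi\ge h\}\cap B_{2R}$ does not cross the second slab. By chaining the events $\mathrm{Exist}$ and $\mathrm{Unique}$, each of the other two slabs contains an open path that crosses $B_{2R}$ and stays within $O(R^{1/4})$ of a line $\{ke_1+ue_2:u\in\Z\}$. Then $B_R$ is connected to $\partial B_{2R}$, while $\mathrm{Unique}(R,h)$ fails. Hence $\bar h\le h_1<h_1/\sqrt\lambda\le h_{**}$.\qed

\begin{thebibliography}{99}

\bibitem{AKN} M.~Aizenman, H.~Kesten and C.~M.~Newman, \emph{Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation}, Comm. Math. Phys. 111 (1987).

\bibitem{BCLM} F.~Barthe, D.~Cordero-Erausquin, M.~Ledoux and B.~Maurey, \emph{Correlation and Brascamp--Lieb inequalities for Markov semigroups}, Int. Math. Res. Not. (2011).

\bibitem{BKS} I.~Benjamini, G.~Kalai and O.~Schramm, \emph{First passage percolation has sublinear distance variance}, Ann. Probab. 31 (2003).

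\bibitem{BLM} S.~Boucheron, G.~Lugosi and P.~Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{CC} E.~Carlen and D.~Cordero-Erausquin, \emph{Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities}, Geom. Funct. Anal. 19 (2009).

\bibitem{Cerf} R.~Cerf, \emph{A lower bound on the two-arms exponent for critical percolation on the lattice}, Ann. Probab. 43 (2015).

\bibitem{Cha} S.~Chatterjee, \emph{Superconcentration and Related Topics}, Springer, 2014.

\bibitem{CLN} A.~Chiarini, Z.~Liu and M.~Nitzschner, \emph{Phase transition for strongly correlated percolation models on supercritical Bernoulli clusters}, arXiv:2609.08882.

\bibitem{CN} A.~Chiarini and M.~Nitzschner, \emph{Disconnection and entropic repulsion for the harmonic crystal with random conductances}, Comm. Math. Phys. 386 (2021).

\bibitem{CMT} D.~Contreras, S.~Martineau and V.~Tassion, \emph{Supercritical percolation on graphs of polynomial growth}, Duke Math. J. 173 (2024).

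\bibitem{Del} T.~Delmotte, \emph{Parabolic Harnack inequality and estimates of Markov chains on graphs}, Rev. Mat. Iberoamericana 15 (1999).

\bibitem{DPR} A.~Drewitz, A.~Pr\'evost and P.-F.~Rodriguez, \emph{The sign clusters of the massless Gaussian free field percolate on $\Z^d$, $d\ge3$ (and more)}, Comm. Math. Phys. 362 (2018).

\bibitem{DGRS} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez and F.~Severo, \emph{Equality of critical parameters for percolation of Gaussian free field level-sets}, Duke Math. J. 172 (2023); arXiv:2002.07735.

\bibitem{DKT} H.~Duminil-Copin, G.~Kozma and V.~Tassion, \emph{Upper bounds on the percolation correlation length}, in: In and Out of Equilibrium 3, Birkh\"auser, 2021.

\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion, \emph{Exponential decay of connection probabilities for subcritical Voronoi percolation in $\R^d$}, Probab. Theory Related Fields 173 (2019).

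\bibitem{Fin} H.~Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. 20 (1992).

\bibitem{GRS} S.~Goswami, P.-F.~Rodriguez and F.~Severo, \emph{On the radius of Gaussian free field excursion clusters}, Ann. Probab. 50 (2022).

\bibitem{GM} G.~R.~Grimmett and J.~M.~Marstrand, \emph{The supercritical phase of percolation is well behaved}, Proc. Roy. Soc. London Ser. A 430 (1990).

\bibitem{MOS} E.~Mossel, K.~Oleszkiewicz and A.~Sen, \emph{On reverse hypercontractivity}, Geom. Funct. Anal. 23 (2013).

\bibitem{Mui} S.~Muirhead, \emph{Percolation of strongly correlated Gaussian fields II. Sharpness of the phase transition}, Ann. Probab. 52 (2024).

\bibitem{MRV} S.~Muirhead, A.~Rivera and H.~Vanneuville, \emph{The phase transition for planar Gaussian percolation models without FKG}, Ann. Probab. 51 (2023).

\bibitem{New} C.~M.~Newman, \emph{Normal fluctuations and the FKG inequalities}, Comm. Math. Phys. 74 (1980).

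\bibitem{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm and R.~Servedio, \emph{Every decision tree has an influential variable}, Proc. FOCS (2005).

\bibitem{Pitt} L.~D.~Pitt, \emph{Positively correlated normal variables are associated}, Ann. Probab. 10 (1982).

\bibitem{RS} P.-F.~Rodriguez and A.-S.~Sznitman, \emph{Phase transition and level-set percolation for the Gaussian free field}, Comm. Math. Phys. 320 (2013).

\bibitem{Sev} F.~Severo, \emph{Sharp phase transition for Gaussian percolation in all dimensions}, Ann. H. Lebesgue 5 (2022).

\bibitem{Tim} \'A.~Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. 141 (2013).

\end{thebibliography}

\end{document}
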